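# Blowup for wave maps into the hyperbolic plane, and naked singularities from smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that wave maps from $\mathbb R^{1+d}$ into the hyperbolic plane can blow up from smooth data in every dimension $d\ge3$. Projected to any closed hyperbolic surface, the solutions are discretely self-similar. The construction persists when the map is coupled to gravity with any strength. It gives naked singularities from $C^\infty$ asymptotically flat data for the $(3+1)$-dimensional Einstein–wave map system. It also gives naked singularities from $C^\infty$ Kaluza–Klein data for the Einstein vacuum equations in every spacetime dimension $D\ge6$. The proofs use no numerics.

## 1. Introduction

Subscripts $1,2$ on a complex quantity denote its real and imaginary parts. Let $\mathbb H=\{u\in\mathbb C:u_2>0\}$, with metric $h=|du|^2/u_2^2$. For a constant $\gamma\ge0$ we study
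$$\Box_g u+\frac{i}{u_2}\,g^{\mu\nu}\partial_\mu u\,\partial_\nu u=0,\qquad \operatorname{Ric}(g)=\gamma\,u^*h. \tag{1.1}$$
For $\gamma=0$ and flat $g$ this is the wave maps equation. For $\gamma=\frac12$ it is the Einstein–axion–dilaton system.

Glogić, Hilditch and Wallauch [GHW] constructed discretely self-similar blowup for $\Box\theta+\partial^\mu\theta\,\partial_\mu\theta=0$ and proved its stability up to finite codimension. That equation is linear in $e^\theta$. It serves as a model for the singularities of geometric wave equations and of gravitational collapse. We treat these two problems directly.

### Previous results

**Wave maps.** Smooth wave maps into hyperbolic space are globally regular for $d=1$ [Gu] and $d=2$ [KS, ST, T]. For spherical targets, blowup occurs when $d\ge3$ [Sh].

For negatively curved targets, blowup was known for specially constructed metrics of variable curvature: for $d=7$ [CST], for $d\ge8$ [DG], and most recently for $d=6$ [W]. As noted in [W], this does not address dimensions $3,4,5$ or the constant-curvature target.

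**Naked singularities.** The examples of Christodoulou for the Einstein–scalar field system [C2], their higher-dimensional vacuum counterparts [AZ], and the $(3+1)$-dimensional vacuum examples [RS, S] all have data of limited regularity.

Examples with smooth data are known for dust [C1] and perfect fluids [GHJ]. For the scalar field, Reiterer and Trubowitz [RT] constructed Choptuik's analytic solution near the past light cone of its singularity, with computer assistance. Cicortas and Rodnianski [CR] constructed locally naked singularities from $C^3$ data in $2+1$ dimensions. To my knowledge, no naked singularity with smooth data was known in vacuum, with either Euclidean or Kaluza–Klein asymptotics.

### New results

**Theorem 1.** There are radial, real analytic wave maps $u^{(n)}:\{(t,x)\in\mathbb R^{1+3}:t<|x|\}\to\mathbb H$ and positive numbers $k_n\to1$, $c_n\to\infty$ such that
$$u^{(n)}(\lambda t,\lambda x)=\lambda^{k_n}u^{(n)}(t,x)\quad(\lambda>0),\qquad |\partial_tu^{(n)}(t,0)|_h=\frac{c_n}{|t|}\quad(t<0).$$
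Moreover:

(a) For every $d\ge3$ there are smooth data for wave maps $\mathbb R^{1+d}\to\mathbb H$, trivial outside a compact set, whose solution breaks down in finite time.

(b) Every closed hyperbolic surface $N$ has a Riemannian covering $\pi:\mathbb H\to N$ such that each $\pi\circ u^{(n)}$ is discretely, but not continuously, self-similar.

(c) Each $u^{(n)}$ is stable up to finite codimension, with no symmetry assumption. Precisely, let $B\subset\mathbb R^3$ be the unit ball and let $m$ be large. The data of $u^{(n)}$ at $t=-1$ lie on a $C^1$ submanifold of finite codimension in $H^m(B)\times H^{m-1}(B)$ with the following property. Each solution $u$ with data on it exists for $-1\le t<0$, $|x|\le -t$, and the data of $\lambda^{-k_n}u(\lambda\,\cdot)$ at $t=-1$ converge to those of $u^{(n)}$ as $\lambda\to0$.

Hyperbolic spaces contain totally geodesic copies of $\mathbb H$. So large-data global regularity for wave maps into hyperbolic space holds **if and only if $d\le2$**.

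**Theorem 2.** Let $\gamma>0$. There are $C^\infty$ spherically symmetric Cauchy data for (1.1) on $\mathbb R^3$ that contain no trapped symmetry spheres and, outside a ball, are those of a static Schwarzschild slice with constant $u$. Their maximal globally hyperbolic future development has the following properties, where $r$ is the area radius.

(a) The centre is a timelike geodesic of finite length. The scalar curvature along it is $-\gamma c^2/\tau^2$, where $\tau$ is the remaining proper time and $c>0$.

(b) Every outgoing null geodesic from the centre is future complete, and $r\to\infty$ along it.

(c) Future null infinity is incomplete. That is, there are a complete outgoing null cone $C$ in the Schwarzschild region and a constant $\Lambda$ such that every ingoing radial null geodesic leaving $C$ with $dr/d\lambda=-1$ has affine length at most $\Lambda$.

Property (c) is the standard criterion for a naked singularity [C3, RS].

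**Theorem 3.** For every $D\ge6$ there are $C^\infty$ data for the Einstein **vacuum** equations on $\mathbb R^3\times\mathbb T^{D-4}$ that, outside a compact set, are the product of a static Schwarzschild slice and a flat torus. Their maximal development satisfies (b) and (c), for the geodesics orthogonal to the tori. Its central geodesics have finite length, and the Kretschmann scalar along them is at least $c^4/(4\tau^4)$.

We do not compute the codimension in Theorem 1(c). We do not claim that the data in Theorems 2 and 3 are generic, so these theorems do not disprove weak cosmic censorship in its usual form.

### Method

We look for solutions that are self-similar up to the isometries $u\mapsto\lambda^ku$ of $\mathbb H$. Self-similarity up to target isometries appears in [C2, HE]. For $\gamma=\frac12$, Antonelli and Hatefi [AH] found several solutions of our type numerically.

The key observation is that there is an explicit solution of this type that is singular on the axis but analytic across the light cone. For $\gamma=0$ it is
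$$u=t+i|x|.$$
Solutions that are regular on the axis spiral around this one, and each half-turn produces a solution that is regular in both places. This mechanism is known from Bizoń's equivariant wave maps [B] and from the Hunter solutions of the Euler–Poisson system, constructed by Sandine [Sa]. Here it requires two nondegeneracy conditions. We verify them for all $\gamma$ at once, by Liouville's theorem and a monodromy argument.

## 2. The equations

### 2.1 Spherical symmetry

Let $g=-\Omega^2dU\,dV+r^2g_{S^2}$ with $r_U<0<r_V$. Set
$$L=\frac r{r_V}\partial_V,\quad \underline L=\frac r{r_U}\partial_U,\quad A=-\frac{\Omega^2}{4r_Ur_V}=\frac1{|\nabla r|^2},\quad a=\frac{Lu}{u_2},\quad b=\frac{\underline Lu}{u_2}.$$
The vectors $L$ and $-\underline L$ are future directed. The inverse metric on the quotient by rotations is $(L\otimes\underline L+\underline L\otimes L)/(2Ar^2)$.

The angular Einstein equation is $rr_{UV}=(A-1)r_Ur_V$. The $VV$ equation is $\partial_V(\Omega^{-2}r_V)=-\frac\gamma2r\Omega^{-2}|u_V|_h^2$, and the $UU$ equation is analogous. The wave map equation is
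$$u_{UV}+\frac{r_Uu_V+r_Vu_U}{r}+\frac{i\,u_Uu_V}{u_2}=0.$$
In the new variables these equations read, respectively,
$$[L,\underline L]=(A-2)(L-\underline L),\qquad\text{with } Lr=\underline Lr=r, \tag{2.1}$$
$$L\log A=1-A+\tfrac\gamma2|a|^2,\qquad \underline L\log A=1-A+\tfrac\gamma2|b|^2, \tag{2.2}$$
$$\underline La=-(A-1+ib_1)a-b,\qquad Lb=-(A-1+ia_1)b-a. \tag{2.3}$$

Conversely, suppose (2.1)–(2.3) hold on a simply connected surface with frame $L,\underline L$ and with $A,r>0$. By (2.3),
$$Lb-\underline La=(A-2)(a-b)+(a_1b_2-a_2b_1).$$
The imaginary and real parts of this identity are the integrability conditions for $\log u_2$ and for $u_1$. So a map $u$ with $Lu=u_2a$ and $\underline Lu=u_2b$ exists, and it is a wave map.

The tensor $\operatorname{Ric}-\gamma u^*h$ is then a function $\varphi$ times the quotient metric. The contracted Bianchi identity gives $\varphi\,dr=0$. Hence $\varphi=0$, and (1.1) holds.

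### 2.2 Self-similar solutions

Consider the following system for $\sigma(\theta)\in\mathbb R$ and $a(\theta),b(\theta)\in\mathbb C$, where a dot denotes $d/d\theta$:
$$\begin{aligned}
\dot\sigma&=2-A, &\qquad A&:=1+\tfrac\gamma2\big(\sigma|a|^2+(1-\sigma)|b|^2\big),\\
\sigma\dot a&=(A-1+ib_1)a+b, & (\sigma-1)\dot b&=(A-1+ia_1)b+a.
\end{aligned} \tag{2.4}$$
Put $X=\sigma a+(1-\sigma)b$. Differentiation gives
$$\dot A=\tfrac\gamma2A(|a|^2-|b|^2),\qquad \dot X=a_1b_2-a_2b_1 . \tag{2.5}$$
So $A$ keeps its sign and $k:=X_2$ is constant. Assume $A>0$ and $k>0$. In coordinates $(\theta,r)$ define
$$L=r\partial_r+(1-\sigma)\partial_\theta,\qquad \underline L=r\partial_r-\sigma\partial_\theta,\qquad u=\frac Xk\,r^k\exp\!\int(a_2-b_2)\,d\theta. \tag{2.6}$$
Equations (2.4) and (2.5) imply (2.1)–(2.3). They also give $r\partial_ru=u_2X$ and $\partial_\theta u=u_2(a-b)$, so that $Lu=u_2a$ and $\underline Lu=u_2b$. We obtain a solution of (1.1) on which the dilation $r\mapsto\lambda r$ multiplies $g$ by $\lambda^2$ and $u$ by $\lambda^k$.

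If $\gamma=0$, then $A=1$. With $t=(2\sigma-1)r$ we get $L=r(\partial_r+\partial_t)$ and $\underline L=r(\partial_r-\partial_t)$, so $g$ is the Minkowski metric. For every $\gamma$, the axis will be $\sigma=-\infty$, the past light cone of the singularity will be $\sigma=0$, and its future light cone will be $\sigma=1$.

Define
$$\kappa=\frac1{1+\gamma},\qquad A_*=2-\kappa=1+\gamma\kappa,\qquad q_*=\sqrt{\kappa A_*}.$$
System (2.4) has the explicit solution
$$a=a_*:=q_*+i\kappa,\qquad b=b_*:=-q_*+i\kappa,\qquad A=A_*,\qquad k=\kappa. \tag{2.7}$$

### 2.3 Variables adapted to the axis

Where $\sigma<\frac12$, put $\rho=1/(1-2\sigma)$, $z=\rho^2$ and $ds=2\rho\,d\theta$. A prime denotes $d/ds$. With $P=(a+b)/2$ and $Q=(a-b)/2$, system (2.4) becomes $\rho'=(2-A)\rho$ and
$$P'-\rho Q'=-AP-i(P_1P-Q_1Q),\qquad Q'-\rho P'=(2-A)Q-i(P_1Q-Q_1P).$$
Since $X=P-Q/\rho$, we can write
$$P=\rho j+ip,\qquad Q=q+i\rho(p-k)$$
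with $j,p,q$ real. The imaginary part of the second equation is then an identity. Put $l=q-j$ and $Y=(p,q,l)$. The remaining equations are equivalent to
$$\begin{aligned}
(1-z)p'&=q^2-Ap+z\big[(2-A)(p-k)-j^2\big],\\
(1-z)q'&=(2-A-p)q+z\big[(p-A)j-l(p-k)\big],\\
l'&=(2-k)q-(2-p)l,\\
z'&=2(2-A)z,
\end{aligned} \tag{2.8}$$
where $j=q-l$, $A=1+\gamma M$, and
$$M=ql+kp-\tfrac12(p^2+q^2)+\tfrac z2\big(j^2+(p-k)^2\big).$$
The solution (2.7) corresponds to $k=\kappa$ and $Y\equiv Y_*:=(\kappa,q_*,q_*)$.

## 3. Local solutions

We use the classical Briot–Bouquet theorem with parameters.

**Lemma 3.1.** Let $F(\zeta,Y,\lambda)$ and $Y_0(\lambda)$ be analytic, with $F(0,Y_0(\lambda),\lambda)=0$. Suppose that $J=\partial_YF(0,Y_0(\lambda_0),\lambda_0)$ has no eigenvalue in $\{1,2,\dots\}$. Then, for $\lambda$ near $\lambda_0$, the equation $\zeta\,\partial_\zeta Y=F$ has a unique solution that is analytic near $\zeta=0$ and has $Y(0)=Y_0(\lambda)$. This solution is jointly analytic in $(\zeta,\lambda)$.

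*Proof.* Replace $F(\zeta,Y,\lambda)$ by $F(\delta\zeta,Y,\lambda)$ and write $Y=Y_0+\sum_{n\ge1}y_n\zeta^n$. At $\delta=0$ the linearization acts on $y_n$ by $n-J$. It is therefore an isomorphism from $\{\sum n|y_n|<\infty\}$ to $\ell^1$, and the analytic implicit function theorem applies. The Taylor coefficients are determined recursively, which gives uniqueness. ∎

### 3.1 Inner solutions

Put $\zeta=e^{2s}$ and $(p,q,l,z)=(\zeta\tilde p,\sqrt\zeta\,\tilde q,\sqrt\zeta\,\tilde l,\zeta\tilde z)$. Then $A=1+O(\zeta)$, and (2.8) becomes an analytic system
$$2\zeta\partial_\zeta(\tilde p,\tilde q,\tilde l,\tilde z)=\big(\tilde q^2-3\tilde p-k\tilde z,\ 0,\ (2-k)\tilde q-3\tilde l,\ 0\big)+O(\zeta).$$
Lemma 3.1 applies, with eigenvalues $0,0,-\frac32,-\frac32$. For $(k,\epsilon)$ near $(\kappa,0)$ it gives the *inner solution*, whose value at $\zeta=0$ is
$$(\tilde p,\tilde q,\tilde l,\tilde z)=\Big(\frac{1-k\epsilon}3,\ 1,\ \frac{2-k}3,\ \epsilon\Big).$$
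Along this solution
$$z(s)=\epsilon\exp\Big(2s+2\int_{-\infty}^s(1-A)\Big). \tag{3.1}$$

For $\epsilon>0$ the corresponding spacetime has a regular axis. Indeed, let $T=re^{-s}$, so that $\zeta=r^2/T^2$. In the coordinates $(T,r)$ we have $L=r(\partial_r-\sqrt{\tilde z}\,\partial_T)$ and $\underline L=r(\partial_r+\sqrt{\tilde z}\,\partial_T)$. Hence
$$g=A\Big(-\frac{dT^2}{\tilde z}+dr^2\Big)+r^2g_{S^2},\qquad
u=\Big(i+\frac{X_1}k\Big)T^k\exp\int_{-\infty}^sp,$$
where $X_1=\zeta\sqrt{\tilde z}\,(\tilde q-\tilde l)-\tilde q/\sqrt{\tilde z}$. The functions $A$, $\tilde z$ and $u/T^k$ are analytic in $r^2/T^2$, and $A=1$ at $r=0$. So $g$ and $u$ are analytic in Cartesian coordinates across $\{r=0,\ T>0\}$.

On the axis the remaining proper time is $\tau=T/\sqrt\epsilon$, and
$$g^{\mu\nu}h(\partial_\mu u,\partial_\nu u)=-|\partial_\tau u|_h^2=-\frac{c^2}{\tau^2},\qquad c^2=k^2+\frac1\epsilon. \tag{3.2}$$

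### 3.2 The limit $\epsilon=0$

On the invariant set $z=0$, the function $E=ql-(2-k)p$ satisfies $E'=-AE$. On $\{z=E=0\}$, with $w=q^2$, system (2.8) reduces to
$$p'=w-Ap,\qquad w'=2(2-A-p)w,\qquad A=1+\gamma M,\quad M=2p-\tfrac12(p^2+w). \tag{3.3}$$
This planar system does not depend on $k$. It has the equilibrium $(\kappa,q_*^2)$, with Jacobian
$$\begin{pmatrix}-A_*^2&\frac12(1+A_*)\\ -2\kappa A_*(1+\gamma A_*)&\gamma\kappa A_*\end{pmatrix}.$$
The trace is $-A_*$ and the determinant is $2A_*$. Since $1\le A_*<2$, the equilibrium is a stable focus.

It follows that for every $k$ the point
$$Y_k=\big(\kappa,\ q_*,\ (2-k)q_*/A_*\big)$$
is an equilibrium of (2.8) restricted to $z=0$. Its eigenvalues are $2\kappa\nu$, $2\kappa\bar\nu$ and $-A_*=-4\kappa\mu$, where
$$\nu=-\mu+i\omega,\qquad \mu=\frac{A_*}{4\kappa}>0,\qquad \omega=\frac{\sqrt{8A_*-A_*^2}}{4\kappa}>0. \tag{3.4}$$
The invariant plane belonging to the two nonreal eigenvalues is tangent to $\{E=0\}$.

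**Lemma 3.2.** The inner solution with $(k,\epsilon)=(\kappa,0)$ lies in $\{z=E=0\}$ and tends to $Y_*$ as $s\to\infty$.

*Proof.* We have $z=0$ by (3.1). As $s\to-\infty$, $E\to0$ and $A\to1$, so $E'=-AE$ forces $E\equiv0$. For very negative $s$ the orbit lies in the bounded convex set
$$\mathcal O=\{w>0,\ M>0\}=\{0<w<4p-p^2\}.$$
System (3.3) gives $M'=2A(p-M)$. So orbits cross the parabolic part of $\partial\mathcal O$ inwards, and $\mathcal O$ is forward invariant.

The only equilibria in $\overline{\mathcal O}$ are the focus and the origin. The origin is a saddle whose stable manifold lies in $\{w=0\}$. It therefore has no homoclinic orbit, and our orbit does not converge to it. The vector field (3.3) divided by $Aw$ has divergence $-1/w$, so there is no periodic orbit. The Poincaré–Bendixson theorem now gives convergence to the focus. Since $q>0$ and $E=0$, we get $Y\to Y_*$. ∎

### 3.3 Outer solutions

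Near (2.7) we have $\dot\sigma>0$, so we can use $\sigma$ as the independent variable in (2.4). For $(k,\beta)$ near $(\kappa,q_*)$, prescribe at $\sigma=0$
$$b=-\beta+ik,\qquad a=-\frac{b}{\frac\gamma2|b|^2+ib_1}.$$
Lemma 3.1 applies to the real system for $\sigma\partial_\sigma(a,b)$. Its eigenvalues are $0,0$ and $(A-1\pm ib_1)/(2-A)$, and the last two are not real. We obtain the *outer solution*, which is analytic across $\sigma=0$ and analytic in $(k,\beta)$. It has $X_2=k$.

At $(k,\beta)=(\kappa,q_*)$ it equals (2.7). So, for nearby parameters, it extends over any given compact subinterval of $\{\sigma<1\}$. In the variables of (2.8) we denote it by $Y^{\rm out}(z;k,\beta)$. Note that $l=\beta$ at $z=1$.

**Lemma 3.3.** For $(k,\beta)$ near $(\kappa,q_*)$, the outer solution exists on $0\le\sigma<1$. It converges uniformly there to $(a_*,b_*)$ as $(k,\beta)\to(\kappa,q_*)$.

*Proof.* Only $\frac12\le\sigma<1$ needs an argument. Let $\mathfrak m=\frac\gamma2|a|^2+ia_1$, which is nonzero near $a_*$. Let $b^\sharp=b+a/\mathfrak m$, which vanishes on (2.7). The equation for $b$ reads
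$$(2-A)\,\partial_\sigma b=-\frac{\mathfrak m\,b^\sharp}{1-\sigma}-\tfrac\gamma2(|b|^2-|a|^2)\,b.$$
As long as $\Delta=|a-a_*|+|b^\sharp|$ is small, we therefore have, uniformly in $\sigma$,
$$\partial_\sigma a=O(\Delta),\qquad \partial_\sigma b^\sharp=-\frac{\mathfrak m\,b^\sharp}{(2-A)(1-\sigma)}+O(\Delta).$$
Since $\operatorname{Re}\mathfrak m\ge0$, the singular term does not increase $|b^\sharp|$. Gronwall's inequality gives $\Delta(\sigma)\le C\Delta(\frac12)$. ∎

## 4. Nondegeneracy

Linearize (2.8) at $Y\equiv Y_*$, $k=\kappa$, with $z$ as the independent variable. Denote variations by hats. Then $'=2\kappa z\,d/dz$, $\hat j=\hat q-\hat l$, $\hat A=\gamma(q_*\hat l+\kappa\hat k)$, and
$$\begin{aligned}
(1-z)\hat p'&=2q_*\hat q-A_*\hat p-\kappa\hat A+z\kappa(\hat p-\hat k),\\
(1-z)\hat q'&=-q_*(\hat A+\hat p)+z\big[(\kappa-A_*)\hat j-q_*(\hat p-\hat k)\big],\\
\hat l'&=A_*\hat j+q_*(\hat p-\hat k).
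\end{aligned} \tag{4.1}$$
Write this as $z\,\partial_z\hat Y=\mathcal B(z)\hat Y+\hat k\,\mathcal F(z)$. Both $\mathcal B$ and $\mathcal F$ are rational, finite at $\infty$, and have at most a simple pole, at $z=1$. The homogeneous system is Fuchsian, with three singular points.

- At $z=0$ the exponents are $\nu,\bar\nu,-2\mu$, by (3.4).
- At $z=1$ the residue matrix is
$$\frac1{2\kappa}\begin{pmatrix}A_*-\kappa&-2q_*&*\\2q_*&A_*-\kappa&*\\0&0&0\end{pmatrix},$$
so the exponents are $0$ and $\gamma\pm iq_*/\kappa$.
- At $z=\infty$ the limiting system is $\hat p'=-\kappa\hat p$, $\hat j'=-\kappa\hat j$, $\hat l'=A_*\hat j+q_*\hat p$. So $\mathcal B(\infty)$ is diagonalizable, with eigenvalues $-\frac12,-\frac12,0$.

Call a solution of the homogeneous system on $(0,1)$ *oscillatory* if it is a linear combination of the Frobenius solutions at $z=0$ with exponents $\nu$ and $\bar\nu$.

**Lemma 4.1.**

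(i) If a solution of (4.1) on $(0,1)$ is analytic at both $0$ and $1$, then $\hat Y=0$ and $\hat k=0$.

(ii) A nonzero solution with $\hat k=0$ that is analytic at $z=1$ is not oscillatory.

*Proof.* (i) The solution extends to an entire function. It grows at most polynomially, because $\mathcal B$ and $\mathcal F$ are bounded near $\infty$. So it is a polynomial. If its degree were positive, the degree would be an eigenvalue of $\mathcal B(\infty)$. Hence $\hat Y$ is constant.

The coefficient of $z$ in the first equation now gives $\hat p=\hat k$. The third equation gives $\hat l=\hat q$, and the second gives $\hat A=-\hat k$. The first then gives $2q_*\hat q=(A_*-\kappa)\hat k$. Therefore
$$-\hat k=\hat A=\gamma(q_*\hat q+\kappa\hat k)=\tfrac\gamma2(A_*+\kappa)\hat k=\gamma\hat k.$$
So $\hat k=0$, and then $\hat Y=0$.

(ii) Let $G_0$ and $G_1$ be the monodromy operators about $0$ and $1$, acting on the three-dimensional complex solution space. Each has three distinct eigenvalues, exactly one of which has modulus one.

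No two eigenvalues of $\mathcal B(\infty)$ differ by a nonzero integer. So $G_0G_1$ is conjugate to $e^{2\pi i\mathcal B(\infty)}$, and hence to $\operatorname{diag}(-1,-1,1)$. It follows that
$$R:=G_1+G_0^{-1}=G_0^{-1}(G_0G_1+I)\quad\text{has rank one.}$$

Let $\ell\neq0$ be a linear functional with $\ell G_0=\lambda\ell$ and $|\lambda|=1$. Its kernel is the space of oscillatory solutions. Our solution satisfies $G_1\hat Y=\hat Y$. Suppose that $\ell\hat Y=0$. Then $\ell R\hat Y=(1+\lambda^{-1})\ell\hat Y=0$. Since $R$ has rank one, either $R\hat Y=0$ or $\ell R=0$.

In the first case $G_0\hat Y=-\hat Y$. This is impossible, because $G_0$ has no eigenvalue of modulus one on $\ker\ell$.

In the second case $\ell G_1=-\lambda^{-1}\ell$. Then $\ell$ annihilates the two eigenvectors of $G_1$ whose eigenvalues have modulus different from one. It also annihilates the third eigenvector, $\hat Y$. So $\ell=0$, a contradiction. ∎

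## 5. Matching

Near $Y_*$ we have $A<2$, so (2.8) can be written as $z\,\partial_zY=F(z,Y,k)$. The eigenvalues of $\partial_YF(0,Y_k,k)$ are $\nu,\bar\nu,-2\mu$, independently of $k$. Lemma 3.1 gives an analytic solution $Y^\circ(z,k)$ with $Y^\circ(0,k)=Y_k$. By uniqueness, $Y^\circ(z,\kappa)\equiv Y_*$.

The differences of these three eigenvalues are not real. By Lemma 3.1 again, the variational equation along $Y^\circ(\cdot,k)$ has solutions $z^\nu\phi(z,k)$ and $z^{-2\mu}\psi(z,k)$, with $\phi,\psi$ analytic, nonzero at $z=0$, and $\psi$ real. Fix a small $z_0\in(0,1)$ such that $\operatorname{Re}\phi,\operatorname{Im}\phi,\psi$ form a basis of $\mathbb R^3$ for $0\le z\le z_0$ and $k$ near $\kappa$.

Define coordinates $W=(v,f)\in\mathbb C\times\mathbb R$ by
$$Y=Y^\circ(z,k)+\operatorname{Re}(v\phi)+f\psi.$$
For small $W$, uniformly in these $z$ and $k$,
$$z\,\partial_zv=\nu v+O(|W|^2),\qquad z\,\partial_zf=-2\mu f+O(|W|^2). \tag{5.1}$$

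**Lemma 5.1.** There are $\eta_0,\epsilon_0>0$ and $\mathsf c\in\mathbb C\setminus\{0\}$ with the following property. For $|k-\kappa|\le\eta_0$ and $0<\epsilon\le\epsilon_0$, the inner solution reaches $z=z_0$. Its coordinates $W^{\rm in}(k,\epsilon)=(v,f)$ there are continuous in $(k,\epsilon)$ and satisfy
$$v=\mathsf c\,\epsilon^{\mu-i\omega}(1+\mathcal E),\quad|\mathcal E|\le\tfrac12,\qquad f=o(\epsilon^\mu)\ \text{ uniformly in }k.$$

*Proof.* First take $(k,\epsilon)=(\kappa,0)$. By Lemma 3.2, $W(s)\to0$ within a surface tangent to $\{f=0\}$, and $W(s)\ne0$. So we can choose $s_0$ such that $W(s_0)=(v_0,f_0)$ satisfies $|f_0|<|v_0|=:\delta$, with $\delta$ as small as we like.

For nearby $(k,\epsilon)$, $W(s_0)$ depends continuously on the parameters. By (3.1), $z(s_0)=\epsilon Z(k,\epsilon)$ with $Z$ continuous and positive. Let $y=\log(z/z(s_0))$. From (5.1), $\partial_y|W|\le-\mu|W|+C|W|^2$. For small $\delta$ this gives $|W|\le4\delta e^{-\mu y}$ until $z=z_0$. Duhamel's formula then gives
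$$\big|e^{-\nu y}v-v|_{y=0}\big|\le C\delta^2,\qquad |f|\le C(1+y)e^{-2\mu y}.$$
At $z=z_0$ we have $e^y=z_0/(\epsilon Z)$. Take $\mathsf c=v_0\,(z_0/Z(\kappa,0))^\nu$, and choose first $\delta$ and then $\eta_0,\epsilon_0$ small. ∎

**Proposition 5.2.** For every $\gamma\ge0$ there is a sequence $(k_n,\epsilon_n)\to(\kappa,0)$, with $\epsilon_n>0$, for which the inner solution extends to an analytic solution of (2.4) with $A>0$. Along this solution $\sigma$ starts from $-\infty$, crosses $0$ once, and then increases to $1$. There are constants $\bar A<2$ and $K$ such that
$$1\le A\le\bar A,\qquad |a|,|b|\le K\qquad\text{for }0\le\sigma<1. \tag{5.2}$$

*Proof.* Let $W^{\rm out}(k,\beta)$ be the coordinates of $Y^{\rm out}(z_0;k,\beta)$. Then $W^{\rm out}(\kappa,q_*)=0$.

The differential of $W^{\rm out}$ at this point is injective. Indeed, suppose it annihilates $(\hat k,\hat\beta)$. The corresponding variations of $Y^{\rm out}$ and $Y^\circ$ both solve (4.1) and agree at $z_0$. So they form a single solution that is analytic at $0$ and $1$. Lemma 4.1(i) gives $\hat k=0$ and $\hat\beta=\hat l(1)=0$.

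By Lemma 4.1(ii), $\partial_\beta W^{\rm out}$ has nonzero $f$-component. So the range of the differential is a plane different from $\{f=0\}$.

Choose a vector $\mathbf e$ outside this range. The inverse function theorem gives analytic functions $\mathsf k,\mathsf b,H$ near $W=0$, with values $\kappa,q_*,0$ at $0$, such that
$$W=W^{\rm out}\big(\mathsf k(W),\mathsf b(W)\big)+H(W)\,\mathbf e .$$
The kernel of $dH(0)$ is the range just described. Hence
$$H(v,f)=\operatorname{Re}(\mathsf c'v)+O(|f|+|v|^2)\qquad\text{with }\mathsf c'\neq0.$$

Choose $\epsilon_n'\downarrow0$ with $\mathsf c\mathsf c'(\epsilon_n')^{-i\omega}=(-1)^n|\mathsf c\mathsf c'|$. Let $n$ be large. By Lemma 5.1, $H(W^{\rm in}(k,\epsilon_n'))$ has sign $(-1)^n$ for all $|k-\kappa|\le\eta_0$. Also, $W^{\rm in}\to0$ uniformly as $\epsilon\to0$. So $k-\mathsf k(W^{\rm in}(k,\epsilon))$ has sign $\pm$ at $k=\kappa\pm\eta_0$ for all $\epsilon\le\epsilon_n'$.

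Apply the Poincaré–Miranda theorem on $[\kappa-\eta_0,\kappa+\eta_0]\times[\epsilon_{n+1}',\epsilon_n']$. It gives a point $(k_n,\epsilon_n)$ where both functions vanish. At this point
$$W^{\rm in}(k_n,\epsilon_n)=W^{\rm out}(k_n,\beta_n),\qquad \beta_n:=\mathsf b\big(W^{\rm in}(k_n,\epsilon_n)\big).$$
So the inner solution continues as an outer solution. Since $W^{\rm in}\to0$, we have $(k_n,\beta_n)\to(\kappa,q_*)$. Lemma 3.3 and the definition of $A$ give (5.2) for large $n$. Positivity of $A$ everywhere follows from (2.5). ∎

## 6. Proof of Theorem 1

Take $\gamma=0$ in Proposition 5.2. By §2.2 and §3.1 we obtain analytic wave maps $u^{(n)}$ on $\{t<|x|\}$, homogeneous of degree $k_n\to1$. By (3.2), $c_n=(k_n^2+1/\epsilon_n)^{1/2}\to\infty$.

**(a)** Regard $u^{(n)}$ as a wave map on a subset of $\mathbb R^{1+d}$, independent of the extra variables. Cut off its data at $t=-1$ outside $|x|\le2$, using the global coordinates $(u_1,\log u_2)$. By finite speed of propagation, a smooth solution with these data agrees with $u^{(n)}$ for $|x|\le-t$. So it cannot remain smooth up to $t=0$.

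**(b)** Write $N=\Gamma\backslash\mathbb H$. After conjugation, $\Gamma$ contains a dilation $u\mapsto e^{\ell}u$ with $\ell>0$. Then $\pi\circ u^{(n)}$ is invariant under scaling by $e^{\ell/k_n}$. Since $\pi$ is locally injective, it is not invariant under any scaling by $\lambda\ne1$ close to $1$.

**(c)** In the coordinates $(u_1,\log u_2)$ the equation is a semilinear wave system. Let $\mathcal H^m=H^m(B)\times H^{m-1}(B)$ with $m\ge3$. Data at $t=-1$ close to those of $u^{(n)}$ give a solution $u$ on $\{|x|\le-t,\ -1\le t\le-\frac12\}$, which depends smoothly on the data. Let $\mathcal R$ send these data to the data of $2^{k_n}u(t/2,x/2)$ at $t=-1$. Then $\mathcal R$ is a smooth local map on $\mathcal H^m$ that fixes the data of $u^{(n)}$. Let $S$ be its derivative at the fixed point.

The linearized equation is the flat wave equation plus first- and zeroth-order terms with smooth coefficients. Apply the energy estimate on the truncated cone to all spatial derivatives of order $m-1$. The commutator terms are controlled by the $\mathcal H^{m-1}$ norm. Rescaling multiplies the top-order seminorm $[\,\cdot\,]_m$ by at most a fixed multiple of $2^{-m}$. Thus
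$$[S\psi]_m\le C_0\,2^{-m}[\psi]_m+C_m\|\psi\|_{\mathcal H^{m-1}},\qquad \|S\psi\|_{\mathcal H^{m-1}}\le C_m\|\psi\|_{\mathcal H^{m-1}},$$
with $C_0$ independent of $m$.

Use the norm $[\,\cdot\,]_m+\|\cdot\|_{\mathcal H^{m-1}}$ on $\mathcal H^m$. For large $m$, iteration gives
$$\|S^i\psi\|_{\mathcal H^m}\le4^{-i}\|\psi\|_{\mathcal H^m}+C_{m,i}\|\psi\|_{\mathcal H^{m-1}}.$$
The embedding $\mathcal H^m\subset\mathcal H^{m-1}$ is compact. By Hennion's theorem [H], such an inequality implies that $S$ has essential spectral radius at most $\frac14$. So some circle of radius in $(\frac14,1)$ avoids the spectrum, and the spectral subspace outside it is finite dimensional.

The strong stable manifold theorem [HPS] gives a local $C^1$ manifold through the fixed point, tangent to the complementary spectral subspace, on which the iterates of $\mathcal R$ converge exponentially to the fixed point. This proves (c) along $\lambda=2^{-i}$. Continuous dependence for $-1\le t\le-\frac12$ gives the remaining values of $\lambda$. ∎

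## 7. Proof of Theorem 2

Fix $\gamma>0$ and one solution from Proposition 5.2. Let $\mathcal M_0$ be its self-similar spacetime, including the axis. We truncate $\mathcal M_0$ close to the future light cone $\sigma=1$.

### The initial slice

The function $\mathfrak u=-r\exp\big(-\int d\theta/(1-\sigma)\big)$ satisfies $L\mathfrak u=0$. Near the axis $d\theta/(1-\sigma)=ds/(1+\rho)$, so we can normalize $\mathfrak u=-T$ on the axis. The integral diverges at both ends of the $\theta$-interval. Hence $(\mathfrak u,r)\in(-\infty,0)\times[0,\infty)$ are global coordinates on the quotient.

Let $\Sigma$ be a spacelike curve from the axis with tangent
$$\vartheta L+(1-\vartheta)\underline L=r\partial_r+(\vartheta-\sigma)\partial_\theta,\qquad0<\vartheta<1.$$
Take $\vartheta=\frac12$ near the axis, so that $\Sigma$ is a level set of $T$ there. Keep $\vartheta>\sigma$ until $\sigma$ is very close to $1$. Then return quickly to $\vartheta=\frac12$ and keep this value. On this final part $\frac12<\sigma<1$.

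Choose a point $o$ on the final part with $\sigma(o)$ close to $1$, and rescale so that $r(o)=1$. Let $\underline C$ be the future ingoing ray from $o$. Along it, $d\log r=-d\sigma/((2-A)\sigma)$ and $\mathfrak u\to0$. So, given a small $\eta>0$, we can arrange that $\log r$ decreases by at most $\eta$ along $\underline C$.

Choose null coordinates with $V=-U=\log r$ on the final part of $\Sigma$ and with $\underline C=\{V=0,\ 0\le U<1\}$. Put $\alpha=\partial_V\log r$ and $\underline\alpha=-\partial_U\log r$. Both equal $\frac12$ on the final part of $\Sigma$. Equations (2.1), (2.3) and the first equation of (2.2) become
$$\begin{aligned}
\partial_Ua&=\underline\alpha\,[(A-1+ib_1)a+b], & \partial_U\alpha&=(2-A)\alpha\underline\alpha,\\
\partial_Vb&=-\alpha\,[(A-1+ia_1)b+a], & \partial_V\underline\alpha&=-(2-A)\alpha\underline\alpha,\\
\partial_VA&=\alpha A\,[1-A+\tfrac\gamma2|a|^2].
\end{aligned} \tag{7.1}$$

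### The truncated data

We solve (7.1) on $\mathcal D=\{V\ge0,\ -V\le U<1\}$. On $\underline C$ we keep the data of $\mathcal M_0$. On $\{U=-V\}$ we keep $\alpha=\underline\alpha=\frac12$ and multiply $(a,b)$ by a smooth cutoff $\chi(V)\in[0,1]$, equal to $1$ near $0$ and to $0$ for $V\ge\eta$. We determine $A$ there from
$$\frac{d}{dV}\log A=1-A+\tfrac\gamma4(|a|^2+|b|^2),$$
keeping its value at $o$. Comparison with the untruncated equation gives $1<A\le\bar A$.

System (7.1) is semilinear and in characteristic form. Its smooth solution continues as long as the unknowns stay locally bounded. Near $\underline C$ the solution is that of $\mathcal M_0$.

The remaining equation in (2.2) is propagated. Indeed, the defect $\mathcal C=\underline L\log A-(1-A+\frac\gamma2|b|^2)$ vanishes on both data curves, and (7.1) implies $L\mathcal C=-2(A-1)\mathcal C$. So we obtain a solution of (1.1).

For $U\le-\eta$ this solution is exterior Schwarzschild with constant $u$, and $\Sigma$ is a static slice there. Let $C=\{U=-\eta\}$. Along $C$ we have $a=0$, $r\to\infty$, $1\le A\le\bar A$, and $A-1=O(1/r)$.

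### Existence on all of $\mathcal D$

It remains to treat $U\ge-\eta$. For each $V$, let a subscript $0$ denote the value at $(\max(-V,-\eta),V)$, the past endpoint of the ingoing segment. Put $\varsigma(V)=\int_0^V\alpha_0\,dV'$. Then $\varsigma=V/2$ for $V\le\eta$, and $\varsigma=\log r_0-\eta/2$ for $V\ge\eta$. In particular $\varsigma\to\infty$.

Let $\delta=(2-\bar A)/2$. Assume, as a bootstrap hypothesis on a past subset of this region, that
$$|a|,|b|\le K+1,\qquad A\le2-\delta.$$
Implicit constants below depend only on $K,\bar A,\gamma$. By (7.1), $\alpha,\underline\alpha>0$ and $A\ge1$.

The integral of $\underline\alpha\,dU$ over the data with $-\eta\le U<1$ is at most $2\eta$, and $\underline\alpha$ decreases in $V$. So $\int\underline\alpha\,dU\le2\eta$ on every ingoing segment. The equation for $\alpha$ then gives $\alpha_0\le\alpha\le2\alpha_0$.

It follows that $\partial_V\log\underline\alpha\le-\delta\alpha_0$. All outgoing rays in the region start at $\varsigma\le\eta/2$. Hence
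$$\int\underline\alpha\,dU\lesssim\eta\,e^{-\delta\varsigma}.$$
Integrating the equations for $\partial_Ua$ and $\partial_UA$ gives
$$|a-a_0|+|A-A_0|\lesssim\eta\,e^{-\delta\varsigma}. \tag{7.2}$$

We have $|a_0|\le K$, and $a_0=0$ for $\varsigma\ge\eta/2$. Therefore $\int\alpha|a|\,dV\lesssim\eta$ along each outgoing ray. Since $\partial_V|b|\le\alpha|a|$, we conclude that
$$|a|,|b|\le K+O(\eta),\qquad A\le\bar A+O(\eta).$$
For small $\eta$ this improves the bootstrap hypothesis. So the solution exists on all of $\mathcal D$.

### The causal structure

Glue $\mathcal D$ to the part of $\mathcal M_0$ bounded by the axis, $\Sigma$ and $\underline C$. The result $\mathcal M$ is a smooth solution in which $r$ increases along outgoing rays and decreases along ingoing rays. Its data on $\Sigma\cong\mathbb R^3$ have the form stated in the theorem.

Extend $\mathfrak u$ to $\mathcal D$ as the same function of $U$ as before. The causal past of any point of $\mathcal M$ lies in a compact set, because $\mathfrak u$ is bounded away from $0$ there and $V$ is bounded above in $\mathcal D$. On such a set, $\mathfrak u$ plus a small positive multiple of $r$ is a time function. So every past-inextendible causal curve reaches $\Sigma$. Thus $\mathcal M$ is a globally hyperbolic future development, and it embeds in the maximal one, $\widetilde{\mathcal M}$ [CG].

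Part (a) follows from (3.2) and the trace of the Einstein equation.

Every outgoing ray from the centre crosses $\underline C$ and enters $\mathcal D$. There $r\to\infty$, since $\alpha\ge\alpha_0$. By the Raychaudhuri equation, $r$ is concave in the affine parameter along radial null geodesics. So these rays are complete, which proves (b).

For (c), note that $\partial_V\log(r\underline\alpha)=(A-1)\alpha$. By (7.2) and $A_0-1\lesssim e^{-\varsigma}$, the integral of the right side along outgoing rays is uniformly bounded. So the total decrease of $r$ along an ingoing ray from $C$ satisfies
$$\int_{-\eta}^1r\underline\alpha\,dU\le\Lambda,$$
with $\Lambda$ independent of $V$. If $dr/d\lambda=-1$ initially, concavity gives $dr/d\lambda\le-1$ afterwards. So the ray has affine length at most $\Lambda$ in $\mathcal M$.

It remains to show that such a ray cannot be extended in $\widetilde{\mathcal M}$. Suppose it had a future endpoint $\mathsf p\in\widetilde{\mathcal M}$. Every outgoing cone from the centre of $\mathcal M$ meets the ray. So the whole centre would lie in the compact set $J^-(\mathsf p)\cap J^+(\Sigma)$. This contradicts the unboundedness of the curvature in (a). ∎

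## 8. Proof of Theorem 3

Take $\gamma=\frac12$ in Theorem 2. On $\mathcal M\times\mathbb T^2$ define
$$\mathbf g=g+\mathsf G_{ij}\,dy^idy^j,\qquad \mathsf G=\frac1{u_2}\begin{pmatrix}1&u_1\\u_1&|u|^2\end{pmatrix}.$$
Since $\det\mathsf G=1$, the standard torus reduction formulas give vanishing mixed Ricci components and
$$\operatorname{Ric}(\mathbf g)_{\mu\nu}=\operatorname{Ric}(g)_{\mu\nu}-\tfrac14\operatorname{tr}(\mathsf G^{-1}\partial_\mu\mathsf G\,\mathsf G^{-1}\partial_\nu\mathsf G),\qquad
\operatorname{Ric}(\mathbf g)^i{}_j=-\tfrac12\nabla^\mu(\mathsf G^{-1}\partial_\mu\mathsf G)^i{}_j .$$
The trace in the first formula equals $2(u^*h)_{\mu\nu}$. The second expression vanishes exactly when $u$ is a wave map. So $\mathbf g$ is Ricci flat. It is a globally hyperbolic future development of smooth data with the stated asymptotics.

The maps $y\mapsto2y_0-y$ are isometries, so the slices $\{y=y_0\}$ are totally geodesic. All the geodesics of §7 therefore lift, with the same affine parameters.

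By the Gauss equation, the sectional curvature of $\mathbf g$ on the tangent plane of a fibre is $\frac14g^{\mu\nu}h(\partial_\mu u,\partial_\nu u)$. At the centre this equals $-c^2/(4\tau^2)$.

At a central point, the isometry $(x,y)\mapsto(-x,2y_0-y)$ reverses all five spatial directions. So in an adapted orthonormal frame, every curvature component with an odd number of time indices vanishes. The Kretschmann scalar is then a sum of squares, and
$$\mathbf R_{\alpha\beta\mu\nu}\mathbf R^{\alpha\beta\mu\nu}\ \ge\ 4\Big(\frac{c^2}{4\tau^2}\Big)^2=\frac{c^4}{4\tau^4}.$$
The last paragraph of §7 now applies with this scalar in place of the scalar curvature. This proves the theorem for $D=6$. For $D>6$, take the product with a flat torus $\mathbb T^{D-6}$. ∎
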